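\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\nil}[1]{\langle #1\rangle}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Itheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
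\newtheorem{Inotation}[Itheorem]{Notation}

\title[Nilpotent Grothendieck conjecture for genus zero curves]{The nilpotent Grothendieck conjecture for genus zero curves over finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a hyperbolic curve of genus zero over a finitely generated field of characteristic zero is determined by the quotient of its fundamental group whose geometric part is nilpotent of class three. If only one prime $\ell$ is used, the metabelian quotient of class four suffices. For non-isotrivial curves, in any characteristic, one prime and class two suffice. The three bounds are best possible, the second one for every odd $\ell$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The weak form of Grothendieck's anabelian conjecture for curves is the following statement:

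\medskip
\begin{quote}\itshape
Two hyperbolic curves over a field $k$ finitely generated over $\Q$ are $k$-isomorphic whenever their \'etale fundamental groups are isomorphic over the absolute Galois group $G_k$.
\end{quote}
\medskip

It is a theorem of H.~Nakamura \cite{Nak90b} in genus zero, of A.~Tamagawa \cite{Tam97} for affine curves, and of S.~Mochizuki \cite{Moc99} in general. Mochizuki also showed that the geometric fundamental group may be replaced by its pro-$\ell$ five-step solvable quotient.

\bigskip
\noindent{\bf The nilpotent truncation}
\bigskip

How small a quotient is enough? Nakamura \cite{Nak90a} used the metabelian quotient for lines with four rational punctures over certain number fields. N.~Yamaguchi \cite[Corollary~6.5]{Yam24} proved the following:

\medskip
\begin{quote}\itshape
A curve of type $(0,r)$ with $r\geq5$ over a field finitely generated over $\Q$ is determined by its geometrically metabelian fundamental group. In characteristic $p>0$, the prime-to-$p$ version holds for non-isotrivial curves, up to Frobenius twist.
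\end{quote}
\medskip

Recently Yamaguchi \cite[Theorems~A and~B]{Yam26} extended the characteristic zero statement to all hyperbolic curves not of type $(1,1)$, and showed that in genus zero the pro-$\ell$ metabelian quotient suffices. No further step can be removed from the derived series. However, the commutator subgroup of each of these quotients still has infinite rank. We show that, in genus zero, all but the first few steps of the lower central series can be discarded as well.

Let $X$ be a smooth geometrically connected curve over a field $k$ of characteristic $p\geq0$, with cusps \'etale over $k$. Let $\Delta_X$ be the maximal pro-prime-to-$p$ quotient of its geometric fundamental group. Write $\Delta_X''$ for the second derived subgroup and $\Delta_X=\Delta_X(1)\supset\Delta_X(2)\supset\cdots$ for the lower central series, and put
\[
\Delta_X^{\nil c}:=\Delta_X/\Delta_X''\,\Delta_X(c+1).
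\]
For $c\leq3$, this is simply the maximal nilpotent quotient of class $c$. For a prime $\ell\neq p$, its pro-$\ell$ factor $\Delta_X^{\ell,\nil c}$ is an $\ell$-adic Lie group. We write $\Pi_X^{\nil c}$ and $\Pi_X^{\ell,\nil c}$ for the corresponding extensions of $G_k$. Both are quotients of the geometrically metabelian fundamental group. Our first result is as follows.

\begin{Itheorem}[Theorem~\ref{thm:three}]\label{I:three}
Let $k$ be a field finitely generated over $\Q$, and let $X_1$, $X_2$ be smooth curves over $k$, with $X_1$ hyperbolic of genus zero. Then
\[
X_1\cong_k X_2\iff \Pi_{X_1}^{\nil3}\cong_{G_k}\Pi_{X_2}^{\nil3}.
\]
\end{Itheorem}

With one more step, a single prime is enough, and the isomorphisms themselves can be recovered. An \emph{outer $G_k$-isomorphism} is an isomorphism of geometric groups, taken up to inner automorphisms, that is compatible with the outer actions of $G_k$. We write $\Isom^{\mathrm{out}}_{G_k}$ for the set of these. Our reconstructions use only the outer actions.

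\begin{Itheorem}[Theorem~\ref{thm:four}]\label{I:four}
Under the assumptions of Theorem~\ref{I:three}, for every prime $\ell$ we have
\[
X_1\cong_k X_2\iff \Pi_{X_1}^{\ell,\nil4}\cong_{G_k}\Pi_{X_2}^{\ell,\nil4}.
\]
If $X_1$ has at least four cusps, then the natural map
\[
\Isom_k(X_1,X_2)\to\Isom^{\mathrm{out}}_{G_k}\bigl(\Delta_{X_1}^{\ell,\nil4},\Delta_{X_2}^{\ell,\nil4}\bigr)
\]
is bijective.
\end{Itheorem}

It follows that $X_1$ is determined among curves of genus zero by the outer Galois action on one finite $\ell$-group of class at most four (Corollary~\ref{cor:finite}).

Call a curve of genus zero \emph{isotrivial} if all cross-ratios of its cusps are algebraic over the prime field. We write $X(n)$ for the $n$-th Frobenius twist of $X$, and put $X(n):=X$ if $p=0$.

\begin{Itheorem}[Theorem~\ref{thm:two}]\label{I:two}
Let $k$ be a finitely generated field of characteristic $p\geq0$, and let $\ell\neq p$. Let $X_1$, $X_2$ be smooth curves over $k$, with $X_1$ non-isotrivial of genus zero. Then $\Pi_{X_1}^{\ell,\nil2}\cong_{G_k}\Pi_{X_2}^{\ell,\nil2}$ if and only if $X_1(n_1)\cong_kX_2(n_2)$ for some $n_1,n_2\geq0$.
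\end{Itheorem}

Class one does not suffice, since $\Pi_X^{\nil1}$ is the same for all lines with $r$ rational punctures. The other two bounds are optimal in the following sense, and there is no pro-$\ell$ bound over finite fields.

\begin{Itheorem}[Propositions~\ref{ex:two}, \ref{ex:three} and~\ref{ex:finite}]\label{I:sharp}
\leavevmode
\begin{enumerate}[(1)]
\item Theorem~\ref{I:three} is false with $\nil2$ in place of $\nil3$.
\item For every odd $\ell$, the equivalence in Theorem~\ref{I:four} is false with $\nil3$ in place of $\nil4$.
\item For all $c$ and all primes $\ell\neq p$, there are two hyperbolic curves of genus zero over a finite field of characteristic $p$ which have isomorphic $\Pi^{\ell,\nil c}$ and are not isomorphic up to Frobenius twist.
\end{enumerate}
\end{Itheorem}

As in Nakamura's work \cite{Nak90a,Nak90b}, we look for inertia groups among the subgroups on which Galois acts through the cyclotomic character, and we read off cross-ratios by Kummer theory. The metabelian proofs in \cite{Yam24,Yam26} use the homology of finite abelian coverings, which is not visible in a nilpotent quotient. We use instead the first three graded pieces of the Galois action. The first is a quadratic form with values in $k^\times\otimes\Q_\ell$. The second is controlled, through mixed Tate motives, by the Bloch--Wigner dilogarithm. The third contains the Soul\'e character. They determine the inertia groups, and they determine the cross-ratios up to roots of unity and a common exponent. For Theorem~\ref{I:three}, where the third piece is not available, the exponent $-1$ is excluded by an inequality between volumes of ideal tetrahedra.

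Some questions remain open. The example in Theorem~\ref{I:sharp}(1) has four cusps, and we do not know whether class two suffices in Theorem~\ref{I:three} when there are at least five. We do not know whether the optimal class for $\ell=2$ is three or four. We do not treat positive genus; in type $(1,1)$ even the metabelian quotient is insufficient \cite[Remark~4.3]{Yam26}.

Sections~\ref{sec:kummer} and~\ref{sec:higher} compute the Galois action, and Section~\ref{sec:inertia} reconstructs the inertia groups. Theorem~\ref{I:two} is proved in Section~\ref{sec:noniso}, Theorems~\ref{I:three} and~\ref{I:four} in Section~\ref{sec:zero}, and Theorem~\ref{I:sharp} in Section~\ref{sec:examples}.

\section*{Notation and conventions}

\begin{Inotation}
Throughout, $k$ is a finitely generated field of characteristic $p\geq0$, and $\ell\neq p$ is a prime. We fix a generator of $\Z_\ell(1)$ and write $\chi$ for the $\ell$-adic cyclotomic character; its image is infinite. For a curve $X$ of type $(0,r)$ over $k$ with $r\geq3$, let $E$ be the set of geometric cusps, and put
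\[
N=N_c(X):=\Delta_X^{\ell,\nil c},\qquad \gr^j:=N(j)/N(j+1),\qquad T:=\gr^1,\qquad V:=T\otimes\Q_\ell .
\]
Let $L$ be the $\Q_\ell$-Lie algebra of $N$, with lower central series $L(j)$. For two curves $X_1$, $X_2$, we add indices to $r$, $E$, $T$ and $V$.
\end{Inotation}

We have $T=\Z_\ell^E/\Z_\ell\cdot(1,\dots,1)$. The basis vector $e_i$ is the class of an inertia generator $x_i$ at $i\in E$, and $\sigma e_i=\chi(\sigma)e_{\sigma i}$ for $\sigma\in G_k$. The coordinates $v_i$ of $v\in T$ are defined up to a common additive constant. We call $v$ \emph{inertial} if it is a multiple of some $e_i$, that is, if $r-1$ of its coordinates are equal.

We call $X$ \emph{split} if all cusps are $k$-rational. In that case, for $S\subset E$ with $\#S\geq3$, we write $X_S$ for the curve obtained by filling in the cusps outside $S$. The surjection $N_c(X)\to N_c(X_S)$ forgets the coordinates outside $S$.

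The \emph{cross-ratio} of four ordered points of $\PP^1$ is the element $\lambda$ for which they are projectively equivalent to $(\lambda,0,1,\infty)$. Put $X_\lambda:=\PP^1\setminus\{\lambda,0,1,\infty\}$, with the cusps numbered $1,2,3,4$ in this order. For $p=0$, put $\theta:=(1+\sqrt5)/2$. We call $\lambda$, or the set of four points,
\begin{itemize}
\item \emph{equianharmonic} if $\lambda^2-\lambda+1=0$;
\item \emph{harmonic} if $\lambda\in\{-1,2,1/2\}$;
\item \emph{golden} if $\lambda\in\{\theta^{\pm1},-\theta^{\pm1},\theta^{\pm2}\}$.
\end{itemize}
These conditions do not depend on the ordering. A curve is \emph{exceptional} if $r=4$ and $E$ is harmonic or golden.

The group $k^\times$ is the product of a finite group and a free abelian group. Hence $k^\times\otimes\Z_\ell$ embeds in $H^1(k,\Z_\ell(1))$. We write $[a]$ for the class of $a\in k^\times$, additively. If $[b]=\alpha[a]$ with $\alpha\in\Z_\ell$ and $a$ is not a root of unity, then $\alpha\in\Q$ and $b=a^\alpha$ in $k^\times\otimes\Q$.

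\section{Group-theoretical reconstructions of basic invariants}\label{sec:kummer}

In this section, we collect elementary properties of $N$ and compute the Galois action in class two.

\begin{lemma}\label{lem:group}
Assume that $c\geq2$.
\begin{enumerate}[(1)]
\item Each $\gr^j$ is torsion-free. If $\xi\in L$ has nonzero image in $V$, then its centralizer is $\Q_\ell\xi+L(c)$.
\item An outer $G_k$-automorphism of $N$ that is trivial on $T$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The graded Lie algebra of $N$ is the truncated free metabelian Lie algebra on $T$. Thus, for $2\leq j\leq c$, the module $\gr^j$ is the kernel of $\mathrm{Sym}^{j-1}T\otimes T\to\mathrm{Sym}^jT$, and $\mathrm{ad}(v)$ is multiplication by $v$ on the first factor. For $v\neq0$, the map $\mathrm{ad}(v)$ is therefore injective on $\gr^j$ for $2\leq j<c$, and its kernel on $V$ is $\Q_\ell v$. This gives (1).

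The same holds modulo $\ell$. Hence $\mathrm{ad}\colon\gr^j\to\Hom(T,\gr^{j+1})$ is injective with torsion-free cokernel for $1\leq j<c$. These cokernels are the graded pieces of $\ker(\Out(N)\to\mathrm{GL}(T))$. An open subgroup of $G_k$ acts on the $j$-th one by $\chi^j$, so none of them has a nonzero invariant. This gives (2).
\end{proof}

\begin{lemma}\label{lem:type}
Let $X_1$, $X_2$ be smooth curves over $k$, with $X_1$ of type $(0,r)$ and $r\geq3$. Assume that $\Delta_{X_1}^{\ell,\nil1}\cong\Delta_{X_2}^{\ell,\nil1}$ as $G_k$-modules.
\begin{enumerate}[(1)]
\item The curve $X_2$ is of type $(0,r)$.
\item A $G_k$-equivariant bijection $E_1\to E_2$ that preserves all cross-ratios is induced by a unique $k$-isomorphism $X_1\to X_2$.
\item If $r=3$, then $X_1\cong_kX_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An open subgroup of $G_k$ acts by $\chi$, which has weight $-2$. The Tate module of the Jacobian of the compactification of $X_2$ is a quotient of weight $-1$, so it vanishes. Now compare ranks.

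(2) The bijection is induced by a unique isomorphism over the separable closure. By uniqueness, this isomorphism is $G_k$-invariant.

(3) The homomorphisms $G_k\to S_3$ defined by $E_1$ and $E_2$ have the same kernel. Any two embeddings of a group in $S_3$ are conjugate, so (2) applies.
\end{proof}

From now on, $X_1$ and $X_2$ are of the same type $(0,r)$, with $r\geq3$. We identify $\gr^2$ with $\bigwedge^2T$ by means of the commutator $xyx^{-1}y^{-1}$.

For $X\subset\mathbb A^1_k$ with coordinate $t$, the coefficientwise action of $G_k$ on Puiseux series in $1/t$ defines a section $s$ of $\Pi_X^{\nil c}\to G_k$. It normalizes an inertia group at $\infty$. The next formula is well known; compare \cite{Iha86,Nak90a}.

\begin{lemma}\label{lem:action}
Let $X=\mathbb A^1_k\setminus\{z_1,\dots,z_{r-1}\}$ be split. There are Kummer cocycles $\kappa_{ij}$ of $z_i-z_j$ such that, in $N_2(X)$,
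\begin{equation}\label{eq:action}
s(\sigma)\,x_i\,s(\sigma)^{-1}=\Bigl(x_i\cdot\sum_{j\neq i}\kappa_{ij}(\sigma)\,e_i\wedge e_j\Bigr)^{\chi(\sigma)}\qquad(1\leq i\leq r-1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa_j$ be the Kummer cocycle of the unit $t-z_j$ defined by the roots $t^{1/\ell^n}(1-z_j/t)^{1/\ell^n}$. It vanishes on $s(G_k)$, and $\kappa_j(x_i)=\delta_{ij}$. For $j\neq i$, its restriction to the decomposition group containing $x_i$ is inflated from a Kummer cocycle $\kappa_{ij}$ of $z_i-z_j$. Choose a lift $g\,s(\sigma)$ of $\sigma$ in this decomposition group, with $g\in N$. Then $\kappa_j(g)=\kappa_{ij}(\sigma)$ for $j\neq i$, and $s(\sigma)x_is(\sigma)^{-1}=g^{-1}x_i^{\chi(\sigma)}g$. This is \eqref{eq:action}.
\end{proof}

Now let $X=X_\lambda$ and $v\in T$. Choose a lift $x\in N_2(X)$ of $v$. For $\sigma\in G_k$ with lift $\tilde\sigma$, define $z_\sigma\in\bigwedge^2T$ by
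\[
\tilde\sigma x\tilde\sigma^{-1}=(xz_\sigma)^{\chi(\sigma)} .
\]
The element $z_\sigma\wedge v$ of $\bigwedge^3T=\Z_\ell\cdot e_1\wedge e_2\wedge e_3$ does not depend on $\tilde\sigma$. A change of $x$ changes the function $\sigma\mapsto z_\sigma\wedge v$ by a multiple of $\chi-1$.

\begin{proposition}\label{prop:q}
The function $\sigma\mapsto z_\sigma\wedge v$ is a cocycle with values in $\Z_\ell(1)$. If the coordinates are normalized by $v_4=0$, its class is
\begin{equation}\label{eq:q}
q_\lambda(v)=(v_1-v_2)v_3\,[\lambda]+(v_3-v_1)v_2\,[1-\lambda]+(1+v_1)v_2v_3\,[-1].
\end{equation}
Every outer $G_k$-isomorphism $\Phi\colon N_2(X_{\lambda_1})\to N_2(X_{\lambda_2})$ satisfies
\begin{equation}\label{eq:qinv}
q_{\lambda_2}(\Phi v)=\det(\Phi|_T)\,q_{\lambda_1}(v).
\end{equation}
\end{proposition}

\begin{proof}
Take $x=x_1^{v_1}x_2^{v_2}x_3^{v_3}$ and $\tilde\sigma=s(\sigma)$. In a group of class two we have $(ab)^n=a^nb^n[b,a]^{n(n-1)/2}$. So \eqref{eq:action} gives
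\[
z_\sigma=\sum_{i\neq j}v_i\kappa_{ij}(\sigma)\,e_i\wedge e_j+\frac{\chi(\sigma)-1}{2}\sum_{i<j}v_iv_j\,e_i\wedge e_j .
\]
The function $(\chi-1)/2$ is a Kummer cocycle of $-1$. Hence the coefficient of $e_i\wedge e_j$ is a cocycle of class
\[
s_{ij}=v_i[z_i-z_j]-v_j[z_j-z_i]+v_iv_j[-1].
\]
Substituting $(z_1,z_2,z_3)=(\lambda,0,1)$ in $v_3s_{12}-v_2s_{13}+v_1s_{23}$ gives \eqref{eq:q}. The definition of $z_\sigma\wedge v$ involves only the outer action, whence \eqref{eq:qinv}.
\end{proof}

In particular, $q_\lambda(e_i)=0$ for all $i$, and
\begin{equation}\label{eq:values}
q_\lambda(e_1+e_3)=[\lambda],\qquad q_\lambda(e_1+e_2)=[1/(1-\lambda)],\qquad q_\lambda(e_2+e_3)=[1-1/\lambda].
\end{equation}
Modulo torsion, $q_\lambda$ is a quadratic form on $V$ with values in $k^\times\otimes\Q_\ell$, which we denote by $\bar q_\lambda$. For $p=0$ we have
\begin{equation}\label{eq:exc}
\bar q_{-1}(v)=(v_3-v_1)v_2\,[2],\qquad \bar q_\theta(v)=\bigl((v_1-v_2)v_3-(v_3-v_1)v_2\bigr)[\theta].
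\end{equation}
The first form has radical $\Q_\ell(e_1+e_3)$, and the second is nondegenerate.

\section{The Galois action in classes three and four}\label{sec:higher}

In this section, we assume that $p=0$ and compute the next two pieces of the Galois action. Put $M:=\PP^1_\Q\setminus\{0,1,\infty\}$. Let
\[
D(z):=\operatorname{Im}\mathrm{Li}_2(z)+\arg(1-z)\log|z|
\]
be the Bloch--Wigner function. It has the sign of $\operatorname{Im}z$, and
\[
D(z)=D(1/(1-z))=-D(1-z)=-D(\bar z)
\]
(see \cite[Chapter~I]{Zag07}). We use the following three known results.

\begin{enumerate}[label=(F\arabic*),ref=(F\arabic*),leftmargin=*]
\item\label{F1} For a number field $F$ and $n\geq2$, the regulator $K_{2n-1}(F)\otimes\Q_\ell\to H^1(F,\Q_\ell(n))$ is bijective \cite{Sou79,Sou81,DF85}. By \cite{Bor74}, it follows that $H^1(F,\Q_\ell(2))=0$ if $F$ is totally real.

\item\label{F2} Let $H$ be the class two quotient of the unipotent fundamental group of $M$ at the tangential base point $\overrightarrow{01}$. For $\lambda\in M(F)$, the $H$-torsor of paths from $\overrightarrow{01}$ to $\lambda$ is a torsor in the category of mixed Tate motives over $F$, and $\operatorname{Lie}H=\Q(1)^2\oplus\Q(2)$ \cite[\S\S1--4]{DG05}. Let $\mathcal G=\mathcal U\rtimes\Gm$ be the Tannakian group of this category for the canonical fibre functor. The torsor is then given by a homomorphism $h_\lambda\colon\mathcal G\to H\rtimes\Gm$ over $\Q$ that is the identity on $\Gm$. Let $d_\lambda\colon(\operatorname{Lie}\mathcal U)_2\to\Q$ be its component of degree two.

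The $\ell$-adic realization gives a homomorphism $G_F\to\mathcal G(\Q_\ell)$. Its image is Zariski dense, by Kummer theory and \ref{F1}. Its composite with $h_\lambda$ is $(f_\lambda,\chi)$, where $f_\lambda$ is a cocycle of the $\ell$-adic path torsor.

For each $\iota\colon F\to\CC$, the Hodge realization gives a complex point $\xi_\iota$ of $(\operatorname{Lie}\mathcal U)_2$ with $d_\lambda(\xi_\iota)=D(\iota\lambda)$ for all $\lambda$. Up to a constant factor, $\xi_\iota$ is the degree two part of the logarithm of the element comparing the period isomorphism with its complex conjugate; see \cite[\S\S1--2]{BD94}.

\item\label{F3} Some element of $G_\Q$ acts on $N_4(M)$, up to an inner automorphism, as $1+a\delta$ with $a\neq0$, where $\delta\in\Hom(T,\gr^4)$ is given by
\[
\delta(e_0)=0,\qquad\delta(e_1)=[e_1,[e_0+e_1,[e_0,e_1]]].
\]
This is the leading term of Ihara's power series, together with the nonvanishing of the third Soul\'e character \cite{Iha86,IKY87,Sou81}; see \cite[\S\S5--6]{Iha91}.
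\end{enumerate}

Let $\tilde P$ be the algebraic group of automorphisms of $L$ that act on $V$ by a scalar, and let $P$ be its quotient by the inner automorphisms. Each is a semidirect product of $\Gm$ with a unipotent group on which $\Gm$ acts with positive degrees. In particular, $\Gm$ is its own centralizer.

Suppose that a Galois group maps to $\tilde P$ or $P$, acting on $V$ by $\chi$. The Zariski closure of its image has the form $U\rtimes\Gm$. Here $U$ is the commutator subgroup, so it is also the closure of the image of $\ker\chi$. We shall use the following consequence of \ref{F1}:
\begin{equation}\label{eq:real}
\text{\emph{for $F$ totally real, no lift $G_F\to\Q_\ell(2)\rtimes\Q_\ell^\times$ of $\chi$ has Zariski dense image.}}
\end{equation}

For $X=X_\lambda$, define $C\in\Hom(T,\gr^3)$ by
\[
C(e_1)=[e_1,[e_2,e_3]],\qquad C(e_2)=[e_2,[e_3,e_1]],\qquad C(e_3)=[e_3,[e_1,e_2]].
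\]

\begin{lemma}\label{lem:derivations}
Let $v\in T$.
\begin{enumerate}[(1)]
\item If $X=X_\lambda$ and $C(v)\in[v,\gr^2\otimes\Q_\ell]$, then $v$ is inertial.
\item If $X=M$ and $\delta(v)\in[v,\gr^3\otimes\Q_\ell]$, then $v$ is inertial.
\end{enumerate}
In particular, $C$ and $\delta$ are not inner derivations of $L$.
\end{lemma}

\begin{proof}
We may assume that $v\neq0$.

(1) Write $v=v_1e_1+v_2e_2+v_3e_3$. In the free Lie algebra on the plane $V/\Q_\ell v$, the brackets $[e_2,e_3]$, $[e_3,e_1]$, $[e_1,e_2]$ are equal to $v_1w$, $v_2w$, $v_3w$ for some $w\neq0$. The image of $C(v)$ is therefore $[\sum v_i^2e_i,w]$. It must vanish, so $\sum v_i^2e_i\in\Q_\ell v$, and the nonzero $v_i$ are all equal.

By cyclic symmetry, it remains to exclude $v=e_1+e_2$. In this case $C(v)=-[e_3,[v,e_2]]$. The part of the free Lie algebra that is multilinear in $v,e_2,e_3$ has basis $[v,[e_2,e_3]]$, $[e_3,[v,e_2]]$. It meets $[v,\gr^2\otimes\Q_\ell]$ in the span of the first vector, which does not contain $C(v)$.

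(2) Write $v=ae_0+be_1$. In this case $\gr^j=\mathrm{Sym}^{j-2}T\cdot[e_0,e_1]$. The hypothesis says that $v$ divides $b\,e_1(e_0+e_1)$ in $\mathrm{Sym}\,V$. So $v$ is a multiple of $e_0$, of $e_1$, or of $e_0+e_1=-e_\infty$.
\end{proof}

\begin{proposition}\label{prop:dilog}
Let $c=3$, let $F$ be the algebraic closure of $\Q$ in $k$, and let $\lambda,\lambda_1,\lambda_2\in M(F)$.
\begin{enumerate}[(1)]
\item If $\lambda$ is not totally real, then the Zariski closure in $P$ of the outer action of $G_k$ on $N_3(X_\lambda)$ contains $1+C$.
\item Let $\Phi\colon N_3(X_{\lambda_1})\to N_3(X_{\lambda_2})$ be an outer $G_k$-isomorphism with $\Phi(e_i)=\alpha e_i$ for all $i$. Assume that $\alpha\in\Q$ or that $\lambda_1$ is not totally real. Then $\alpha^2\in\Q$, and
\[
D(\iota\lambda_2)=\alpha^2D(\iota\lambda_1)\qquad\text{for all }\iota\colon F\to\CC .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
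Since $G_k\to G_F$ is surjective, we may assume that $k=F$. The family $X_t$, $t\in M$, defines an outer monodromy representation $\rho\colon\pi_1(M)\to P(\Q_\ell)$. Apply Lemma~\ref{lem:action} over $\Q(t)$. It shows that, on $\ker\chi$, the degree one part of $\rho$ is $\kappa_tA+\kappa_{1-t}B$. Here $\kappa_t$, $\kappa_{1-t}$ are Kummer cocycles, and $A$, $B$ are the derivations
\[
A\colon(e_1,e_2,e_3)\mapsto([e_1,e_2],[e_2,e_1],0),\qquad
B\colon(e_1,e_2,e_3)\mapsto([e_1,e_3],0,[e_3,e_1]).
\]
The Jacobi identity gives $[A,B]=C$, which is not inner. Hence $\rho$ identifies $H_{\Q_\ell}$ with the Zariski closure of the geometric monodromy, and the centre of $H_{\Q_\ell}$ with $1+\Q_\ell C$.

The cocycles $\kappa_t$ and $\kappa_{1-t}$ vanish on the section of $G_\Q$ defined by $\overrightarrow{01}$. By \eqref{eq:real}, the Zariski closure of the image of this section is a copy of $\Gm$. Thus $\rho$ takes values in $H\rtimes\Gm\subset P$. After a choice of path, which preserves the $e_i$, the outer action on $N_3(X_\lambda)$ is therefore $(f_\lambda,\chi)$.

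By \ref{F2}, the Zariski closure of this action is $h_\lambda(\mathcal G)$. If $\lambda$ is not totally real, then $D(\iota\lambda)\neq0$ for some $\iota$. Hence $d_\lambda\neq0$, and $h_\lambda(\mathcal G)$ contains the centre of $H$. This proves (1).

In (2), the isomorphism $\Phi$ becomes an element of $P(\Q_\ell)$. By density, it conjugates $h_{\lambda_1}$ to $h_{\lambda_2}$. It therefore centralizes $\Gm$, so it is the element $\alpha\in\Gm(\Q_\ell)$. Thus $d_{\lambda_2}=\alpha^2d_{\lambda_1}$. Both linear forms are defined over $\Q$, so $\alpha^2\in\Q$ if $d_{\lambda_1}\neq0$. Now evaluate at $\xi_\iota$.
\end{proof}

\section{A group-theoretical reconstruction of inertia groups}\label{sec:inertia}

In this section, we show that outer $G_k$-isomorphisms permute the lines $\Z_\ell e_i$.

\begin{definition}
Let $X$ be split. A vector $v\in T$ is \emph{$c$-cyclotomic} if it has a lift $x\in N_c(X)$ such that $\sigma(x)$ is conjugate to $x^{\chi(\sigma)}$ for every $\sigma\in G_k$.
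\end{definition}

Inertial vectors are $c$-cyclotomic. The property is preserved by outer $G_k$-isomorphisms, by decreasing $c$, and by passing to $X_S$. If $X=X_\lambda$ and $v$ is $2$-cyclotomic, then $q_\lambda(v)=0$.

\begin{lemma}\label{lem:top}
Let $p=0$ and $c\geq3$, and let $v$ be $c$-cyclotomic. Let $\partial\in\Hom(T,\gr^c)$, and suppose that $1+\partial$ lies in the Zariski closure of the image of $G_k$ in $P$. Then $\partial(v)\in[v,\gr^{c-1}\otimes\Q_\ell]$.
\end{lemma}

\begin{proof}
We may assume that $v\neq0$. Put $\xi=\log x$. The conjugacy class of $\xi$ is an orbit of a unipotent group, so it is closed. Hence the elements of $P$ that multiply this class by their scalar on $V$ form a closed subgroup. This subgroup contains the image of $G_k$. So $\xi+\partial(v)=\exp(\mathrm{ad}\,y)\xi$ for some $y$. Then $y$ centralizes $\xi$ modulo $L(c)$. By Lemma~\ref{lem:group}(1), we have $y\in\Q_\ell\xi+y'$ with $y'\in L(c-1)$, and therefore $\partial(v)=[y',v]$.
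\end{proof}

\begin{lemma}\label{lem:totallyreal}
Let $\lambda\neq0,1$ be a totally real algebraic number such that $\lambda$ and $1-\lambda$ are multiplicatively dependent. Then $\lambda$ is harmonic or golden.
\end{lemma}

\begin{proof}
The vectors $(\log|\lambda|_w,\log|1-\lambda|_w)$, for the places $w$ of $\Q(\lambda)$, all lie on one line through the origin.

Suppose that the vector is nonzero at some finite place. By the ultrametric inequality, two of $|\lambda|_w$, $|1-\lambda|_w$, $1$ are equal there, and hence at every place. At a real place, this forces $\lambda\in\{-1,2,1/2\}$.

Otherwise $\lambda$ and $1-\lambda$ are units, and in particular $\lambda\notin\Q$. At a real place, the largest of $|\lambda|$, $|1-\lambda|$, $1$ is the sum of the other two. This holds at no more than one point of each ray from the origin, and the vector determines the real number $\lambda$. Hence $\lambda$ has exactly two conjugates. Its minimal polynomial $f$ has $f(0),f(1)\in\{\pm1\}$ and real roots. So $f$ is $x^2-3x+1$ or $x^2\pm x-1$, and $\lambda$ is golden.
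\end{proof}

\begin{lemma}\label{lem:fourpoints}
Let $X=X_\lambda$, and let $v\in T$ be non-inertial.
\begin{enumerate}[(1)]
\item If $v$ is $2$-cyclotomic, then $\lambda$ and $1-\lambda$ are multiplicatively dependent. In particular, $\lambda$ is algebraic over the prime field.
\item Suppose that $p=0$ and that $v$ is $3$-cyclotomic. Then $X$ is exceptional. If $v_1=v_3$, then $\lambda=-1$. If the $v_i$ are distinct, then $\{v_1,v_2,v_3,v_4\}\subset\PP^1(\Q_\ell)$ is harmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=(v_1-v_2)(v_3-v_4)$ and $b=(v_3-v_1)(v_2-v_4)$. No three coordinates are equal, so $(a,b)\neq(0,0)$. By \eqref{eq:q}, we have $a[\lambda]+b[1-\lambda]=0$ in $k^\times\otimes\Q_\ell$. This proves (1).

In (2), the number $\lambda$ is totally real by Proposition~\ref{prop:dilog}(1) and Lemmas~\ref{lem:top} and~\ref{lem:derivations}(1). So $X$ is exceptional by Lemma~\ref{lem:totallyreal}. If $v_1=v_3$, then $b=0$, so $\lambda$ is a real root of unity, and $\lambda=-1$. If the $v_i$ are distinct, renumber the cusps so that $\lambda=-1$ or $\lambda=\theta$. By \eqref{eq:exc}, the first case is impossible, and in the second case $a=b$. This says that a cross-ratio of the $v_i$ equals $-1$.
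\end{proof}

\begin{lemma}\label{lem:cyclotomic}
Let $X$ be split with $r\geq4$.
\begin{enumerate}[(1)]
\item If $X$ is non-isotrivial, then every $2$-cyclotomic vector is inertial.
\item If $p=0$ and $X$ is not exceptional, then every $3$-cyclotomic vector is inertial.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $v$ is cyclotomic and not inertial. Then either some level set $S$ of the function $i\mapsto v_i$ satisfies $2\leq\#S\leq r-2$, or all $v_i$ are distinct. In the latter case, let $S$ be any pair. Call a set of four cusps \emph{mixed} if exactly two of them lie in $S$. The restriction of $v$ to a mixed set is cyclotomic and non-inertial.

(1) By Lemma~\ref{lem:fourpoints}(1), mixed sets have algebraic cross-ratios. Place one cusp of $S$ and two cusps outside $S$ at $0,1,\infty$. Then all cusps in $S$ are algebraic, and hence so are all cusps outside $S$. This contradicts non-isotriviality.

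(2) By Lemma~\ref{lem:fourpoints}(2), we may assume that $r\geq5$. Suppose that $S$ is a level set. By the same lemma, any two cusps in $S$ are harmonic conjugates with respect to any two cusps outside $S$, and conversely. One of $S$ and $E\setminus S$ has at least three elements. This contradicts the uniqueness of the harmonic conjugate.

So the $v_i$ are distinct, and any four of them form a harmonic set. Move two of them to $0$ and $\infty$. Three others then have all their ratios in $\{-1,2,1/2\}$. But no product of two elements of this set belongs to it.
\end{proof}

\begin{proposition}\label{prop:inertia}
Let $r\geq4$, and let $\Phi\colon N_c(X_1)\to N_c(X_2)$ be an outer $G_k$-isomorphism. Assume one of the following:
\begin{enumerate}[(a)]
\item $c\geq2$, and one of the curves is non-isotrivial;
\item $c\geq3$, $p=0$, and one of the curves is not exceptional;
\item $c\geq4$ and $p=0$.
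\end{enumerate}
Then there are a $G_k$-equivariant bijection $\pi\colon E_1\to E_2$ and an element $\alpha\in\Z_\ell^\times$ with $\Phi(e_i)=\alpha e_{\pi(i)}$ for all $i$. Over a finite extension of $k$ that splits both curves, $\Phi$ induces outer Galois isomorphisms $N_c(X_{1,S})\to N_c(X_{2,\pi(S)})$, and
\begin{equation}\label{eq:power}
[\lambda_2]=\alpha[\lambda_1]
\end{equation}
for any two cross-ratios $\lambda_1$, $\lambda_2$ that correspond under $\pi$.
\end{proposition}

\begin{proof}
Pass to a splitting field. We first show that $\Phi$ or $\Phi^{-1}$ maps each $e_i$ to an inertial vector. In cases (a) and (b), this is Lemma~\ref{lem:cyclotomic}.

In case (c), we may assume that $c=4$ and that both curves are exceptional. Put $v=\Phi(e_i)$. The image of $G_k$ in $G_\Q$ is open, so it contains a power of the element in \ref{F3}. By Lemmas~\ref{lem:top} and~\ref{lem:derivations}(2), among any three coordinates of $v$ two are equal. If $v$ is not inertial, we can thus number $E_2$ so that $v$ is a multiple of $e_1+e_3$. Then $X_2=X_{-1}$ by Lemma~\ref{lem:fourpoints}(2), and $v$ lies in the radical of $\bar q_{-1}$. Number $E_1$ so that $i=1$, and write $X_1=X_\lambda$. By \eqref{eq:qinv}, the vector $e_1$ lies in the radical of $\bar q_\lambda$. But the polar form of $\bar q_\lambda$ at $e_1$ is $u\mapsto u_3[\lambda]-u_2[1-\lambda]$, which is nonzero for exceptional $X_\lambda$. So $v$ is inertial.

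The $e_i$ are pairwise independent, so $\Phi(e_i)=\alpha_ie_{\pi(i)}$ for a bijection $\pi$. The only relation among the $e_i$ is $\sum e_i=0$, so the $\alpha_i$ are equal. Since $\Phi|_T$ is equivariant for the original group $G_k$, so is $\pi$.

For $i\notin S$, let $y$ be the image of $\Phi(x_i)$ in $N_c(X_{2,\pi(S)})$. Then $y$ lies in the commutator subgroup, and $\sigma(y)$ is conjugate to $y^{\chi(\sigma)}$. Galois acts on the torsion-free module $\gr^j$ by $\chi^j$, so $y=1$. The same holds for $\Phi^{-1}$, and hence $\Phi$ descends to an isomorphism. Finally, take $\#S=4$ and $v=e_1+e_3$ in \eqref{eq:qinv}. This gives $\alpha^2[\lambda_2]=\alpha^3[\lambda_1]$.
\end{proof}

Note that $1-\lambda_1$ and $1-\lambda_2$ are corresponding cross-ratios whenever $\lambda_1$ and $\lambda_2$ are.

\section{Bi-anabelian results for non-isotrivial curves}\label{sec:noniso}

In this section, we prove Theorem~\ref{I:two}. If $p>0$, the relative Frobenius $X\to X(n)$ induces a $G_k$-isomorphism of fundamental groups. It identifies the $G_k$-sets of cusps, raises cross-ratios to the power $p^n$, and sends $e_i$ to $p^ne_i$. This gives one implication, and the other is contained in the following theorem.

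\begin{theorem}\label{thm:two}
Let $c\geq2$, and assume that $X_1$ is non-isotrivial. Every outer $G_k$-isomorphism $\Phi\colon N_c(X_1)\to N_c(X_2)$ is induced by a $k$-isomorphism $X_1(n_1)\to X_2(n_2)$ for some $n_1,n_2\geq0$.
\end{theorem}

\begin{proof}
Let $\pi$ and $\alpha$ be as in Proposition~\ref{prop:inertia}, and let $k'$ be a splitting field. Let $\lambda_1$ be a transcendental cross-ratio of $X_1$. By \eqref{eq:power}, we have $\alpha\in\Q$, and the corresponding cross-ratio $\lambda_2$ is transcendental.

If $p>0$, write $\lambda_i=\mu_i^{p^{m_i}}$, where $\mu_i\in k'$ is not a $p$-th power, and put $\alpha'=\alpha p^{m_1-m_2}$. If $p=0$, put $\mu_i=\lambda_i$ and $\alpha'=\alpha$. Write $\alpha'=a/b$ in lowest terms. Up to roots of unity, we have $\mu_2^b=\mu_1^a$ and $(1-\mu_2)^b=(1-\mu_1)^a$. Hence, in $\Omega^1_{k'/\Z}$,
\[
b\,\frac{d\mu_2}{\mu_2}=a\,\frac{d\mu_1}{\mu_1},\qquad b\,\frac{d\mu_2}{1-\mu_2}=a\,\frac{d\mu_1}{1-\mu_1}.
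\]
Both $d\mu_i$ are nonzero, and $a$, $b$ are coprime. So neither $a$ nor $b$ vanishes in $k'$. Dividing one equation by the other gives $\mu_1=\mu_2$, and then $\alpha'=1$. Thus $\alpha=1$ if $p=0$, and $\alpha=p^{n_1-n_2}$ for some $n_1,n_2\geq0$ if $p>0$. After twisting, we may assume that $\alpha=1$ and that $\pi$ preserves every transcendental cross-ratio.

Consider four cusps $(\lambda,0,1,\infty)$ of $X_1$ with $\lambda$ algebraic. Some other cusp $t$ is transcendental. Then $\lambda=(\lambda/t)\cdot t$ is the product of the cross-ratios of $(\lambda,0,t,\infty)$ and $(t,0,1,\infty)$. Both factors are transcendental, and the same product formula holds for $X_2$. So $\pi$ preserves all cross-ratios. By Lemma~\ref{lem:type}(2), it comes from a $k$-isomorphism. This isomorphism agrees with $\Phi$ on $T$, and hence induces $\Phi$ by Lemma~\ref{lem:group}(2).
\end{proof}

\section{Bi-anabelian results in characteristic zero}\label{sec:zero}

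In this section, we assume that $p=0$ and prove Theorems~\ref{I:three} and~\ref{I:four}. We first need an inequality for the Bloch--Wigner function.

\begin{lemma}\label{lem:triangle}
Let $z,z'\in\CC\setminus\{0,1\}$ satisfy $|zz'|=|(1-z)(1-z')|=1$ and $|D(z)|=|D(z')|$. Then $|z|$, $|1-z|$, $1$ form a geometric progression in some order.
\end{lemma}

\begin{proof}
For a possibly degenerate triangle with sides $e^{y_1},e^{y_2},e^{y_3}$ and opposite angles $\beta_1,\beta_2,\beta_3$, put
\[
\vol(y_1,y_2,y_3):=-\sum_i\int_0^{\beta_i}\log(2\sin x)\,dx .
\]
This function is continuous and symmetric, and depends only on the similarity class of the triangle. For the triangle with vertices $0,1,z$, it equals $|D(z)|$, the volume of the ideal tetrahedron with vertices $0,1,z,\infty$ \cite[Chapter~I]{Zag07}. The laws of sines and cosines give, for $\{i,j,m\}=\{1,2,3\}$,
\[
d\vol=-\sum_iy_i\,d\beta_i,\qquad d\beta_i=\cot\beta_m\,(dy_i-dy_j)+\cot\beta_j\,(dy_i-dy_m).
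\]

Up to order and scaling, the logarithms of the sides are $(u,0,-v)$ for $z$ and $(v,0,-u)$ for $z'$, with $u,v\geq0$. We must show that $u=v$. Suppose that $u>v$. For $0<t<1$, both $(tu,0,-tv)$ and $(tv,0,-tu)$ define nondegenerate triangles. We have
\[
\frac{d}{dt}\vol(tu,0,-tv)=-t\,Q_t(u,v),
\]
where, with $R=e^{t(u+v)}$,
\begin{gather*}
Q_t(u,v)=v^2\cot\beta_1+(u+v)^2\cot\beta_2+u^2\cot\beta_3=\frac{u^2R+v^2R^{-1}+2uv\cos\beta_2}{\sin\beta_2},\\
2\cos\beta_2=R+R^{-1}-e^{-t(u-v)}.
\end{gather*}
The angle $\beta_2$ is opposite to the middle side, so it is acute. Exchanging $u$ and $v$ fixes $R$, decreases $u^2R+v^2R^{-1}$ and $\cos\beta_2$, and increases $\sin\beta_2$. Hence $Q_t(u,v)>Q_t(v,u)$. Integration gives $\vol(u,0,-v)<\vol(v,0,-u)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sign}
Let $\lambda_1,\lambda_2\neq0,1$ lie in a number field $F$, and let $\alpha=\pm1$. Suppose that
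\[
[\lambda_2]=\alpha[\lambda_1],\qquad[1-\lambda_2]=\alpha[1-\lambda_1],\qquad D(\iota\lambda_2)=D(\iota\lambda_1)\quad\text{for all }\iota\colon F\to\CC.
\]
\begin{enumerate}[(1)]
\item If $\alpha=1$, then $\lambda_1=\lambda_2$.
\item If $\alpha=-1$ and $\ell=2$, then $\lambda_1$ is equianharmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $|z|$ and $|1-z|$ determine $z\in\CC$ up to conjugation. Together with $D(z)$, they determine $z$. This proves (1).

In (2), the elements
\[
\zeta_1=\lambda_1\lambda_2,\qquad\zeta_2=\frac1{(1-\lambda_1)(1-\lambda_2)},\qquad\zeta_3=\frac1{\zeta_1\zeta_2}
\]
are roots of unity of odd order. The substitution $\lambda_i\mapsto1/(1-\lambda_i)$ preserves the hypotheses and permutes the $\zeta_j$ cyclically.

Suppose that $\lambda_1$ is not equianharmonic, and fix $\iota$. By Lemma~\ref{lem:triangle}, after such substitutions, $z=\iota\lambda_1$ satisfies $|z||1-z|=1$. The first paragraph then shows that $\iota\lambda_2=1-\bar z$. Hence $\iota\zeta_1=z(1-\bar z)$ and $\iota\zeta_2=1/\overline{\iota\zeta_1}=\iota\zeta_1$. Moreover,
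\[
\operatorname{Re}\iota\zeta_1=\tfrac12\bigl(1-|z|^2-|1-z|^2\bigr)<-\tfrac12,
\]
since $|z|$ and $|1-z|$ have product $1$ and are not both equal to $1$.

Thus the original triple $(\zeta_1,\zeta_2,\zeta_3)$ has a repeated entry $\zeta$, and $\operatorname{Re}\iota\zeta<-1/2$. A triple has at most one repeated value, so $\zeta$ does not depend on $\iota$. The only root of unity all of whose conjugates have real part less than $-1/2$ is $-1$. This contradicts the oddness of the order.
\end{proof}

\begin{theorem}\label{thm:four}
Let $r\geq4$. Every outer $G_k$-isomorphism $\Phi\colon N_4(X_1)\to N_4(X_2)$ is induced by a unique $k$-isomorphism $X_1\to X_2$.
\end{theorem}

Together with Lemma~\ref{lem:type}, this proves Theorem~\ref{I:four}.

\begin{proof}
Uniqueness holds because an isomorphism is determined by its effect on cusps. By Theorem~\ref{thm:two}, we may assume that both curves are isotrivial. Let $\pi$ and $\alpha$ be as in Proposition~\ref{prop:inertia}.

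Restrict $\Phi$ to three cusps. We obtain an outer automorphism of $N_4(M)$ that acts on $T$ by $\alpha$ and commutes with a nontrivial power of $1+a\delta$. It conjugates $\delta$ to $\alpha^3\delta$, and $\delta$ is not inner. Hence $\alpha^3=1$.

If some cross-ratio of $X_1$ is not a root of unity, then $\alpha\in\Q$ by \eqref{eq:power}. Otherwise all cross-ratios are equianharmonic, and $\alpha^2\in\Q$ by Proposition~\ref{prop:dilog}(2). In both cases $\alpha=1$. By Proposition~\ref{prop:dilog}(2) and Lemma~\ref{lem:sign}(1), the bijection $\pi$ preserves all cross-ratios. We conclude by Lemmas~\ref{lem:type}(2) and~\ref{lem:group}(2).
\end{proof}

In class three, the exceptional curves need a separate argument.

\begin{lemma}\label{lem:exceptional}
Let $\ell=2$, and let $X_1$, $X_2$ be exceptional. If there is an outer $G_k$-isomorphism $\Phi\colon N_2(X_1)\to N_2(X_2)$, then $X_1\cong_kX_2$.
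\end{lemma}

\begin{proof}
We form the maps $q_\lambda$ over a splitting field. By \eqref{eq:qinv} and \eqref{eq:exc}, the curves are both harmonic or both golden.

In the harmonic case, number the cusps so that both cross-ratios equal $-1$. The actions on cusps are homomorphisms $\rho_1,\rho_2\colon G_k\to W$, where $W$ is the dihedral group of order $8$ that preserves the partition $\{1,3\}\mid\{2,4\}$. Let $Z$ be its centre. The quotient $W/Z$ is detected by the determinant on $V$ and the action on the radical $\Q_\ell(e_1+e_3)$. Both are preserved by $\Phi$, so $\rho_2=\eta\rho_1$ for a character $\eta\colon G_k\to Z$. Comparing traces on $V$, we see that $\eta$ is trivial on $\rho_1^{-1}(Z)$. Hence $\eta$ is the pullback of a homomorphism $W/Z\to Z$. Each such homomorphism is the commutator with an element of $W$. So $\rho_1$ and $\rho_2$ are conjugate in $W$. Since $W$ preserves the cross-ratio, Lemma~\ref{lem:type}(2) applies.

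In the golden case, put $\Gamma=\langle-1,\theta\rangle$. By \eqref{eq:q}, each $q_\lambda$ induces a function $T/2T\to\Gamma/\Gamma^2$. By \eqref{eq:qinv}, the map $\Phi$ respects these functions. The nonzero vectors of $T/2T$ are the four $e_i$, where the function is trivial, and the three sums $e_i+e_j$, which span a plane.

Number $E_1$ so that $\lambda_1=\theta$. By \eqref{eq:values}, the values at $e_1+e_3$ and $e_1+e_2$ are the nontrivial classes of $\theta$ and $-\theta$. Hence $\Phi$ modulo $2$ preserves the plane and permutes the $e_i$. This gives a $G_k$-equivariant bijection $E_1\to E_2$. The corresponding cross-ratio $\lambda_2$ satisfies $\lambda_2\equiv\theta$ and $1/(1-\lambda_2)\equiv-\theta$ modulo $\Gamma^2$. The first condition gives $\lambda_2=\theta^{\pm1}$. The second excludes $\theta^{-1}$, since $1/(1-\theta^{-1})=\theta^2$. So Lemma~\ref{lem:type}(2) applies again.
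\end{proof}

\begin{theorem}\label{thm:three}
If there is an outer $G_k$-isomorphism $\Delta_{X_1}^{\nil3}\to\Delta_{X_2}^{\nil3}$, then $X_1\cong_kX_2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:type}(3), Theorem~\ref{thm:two} and Lemma~\ref{lem:exceptional}, we may assume that $r\geq4$, that both curves are isotrivial, and that one is not exceptional. For every $\ell$, Proposition~\ref{prop:inertia} then gives a pair $(\pi_\ell,\alpha_\ell)$. It suffices to show that $\pi_2$ preserves cross-ratios.

Suppose first that all cross-ratios of $X_1$ are equianharmonic. By \eqref{eq:power}, so are those of $X_2$. If $\lambda_1$ and $\lambda_2$ correspond under $\pi_2$ and are different, they are complex conjugates. Proposition~\ref{prop:dilog}(2) then gives $\alpha_2^2=-1$, which is impossible in $\Z_2$.

Suppose next that some cross-ratio of $X_1$ is not equianharmonic. Then some cross-ratio is not a root of unity, so every $\alpha_\ell$ is rational. Let $R_i\subset\bar k^\times\otimes\Q$ be the finite set of classes of all cross-ratios of $X_i$. We have $R_1\neq\{0\}$ and $R_2=\alpha_\ell R_1$ for every $\ell$. Hence $|\alpha_\ell|$ is independent of $\ell$. This rational number is a unit at every prime, so $\alpha_2=\pm1$. By Proposition~\ref{prop:dilog}(2), we can apply Lemma~\ref{lem:sign} to any cross-ratios that correspond under $\pi_2$. Part (2) excludes $\alpha_2=-1$, and part (1) finishes the proof.
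\end{proof}

Let $\Delta_X[n]$ be the quotient of $N_4(X)$ by the closed subgroup generated by the $\ell^n$-th powers. It is a finite $\ell$-group.

\begin{corollary}\label{cor:finite}
For every hyperbolic curve $X_1$ of genus zero over $k$ and every $\ell$, there is an $n$ with the following property. If $X_2$ is a curve of genus zero over $k$ and there is an outer $G_k$-isomorphism $\Delta_{X_1}[n]\to\Delta_{X_2}[n]$, then $X_1\cong_kX_2$.
\end{corollary}

\begin{proof}
Choose $m\geq2$ such that the subgroup of $N_2(X_1)$ generated by the $\ell^m$-th powers meets $\bigwedge^2T$ inside $\ell^2\bigwedge^2T$. Let $k'/k$ be the finite extension cut out by the outer action on $\Delta_{X_1}[m]$. Let $X_2$ satisfy the hypothesis for $n=m$; it then has $r$ cusps. Since $G_{k'}$ acts trivially on $T_2/\ell^m$, it fixes these cusps, and $\chi\equiv1\pmod{\ell^m}$ on $G_{k'}$.

For any four cusps of $X_2$, the cocycles in Proposition~\ref{prop:q} therefore vanish modulo $\ell^2$ on $G_{k'}$. By \eqref{eq:values}, every cross-ratio of $X_2$ has the form $x^{\ell^2}$ for a $k'$-point of the curve $x^{\ell^2}+y^{\ell^2}=1$. There are finitely many such points \cite[Chapter~VI]{FW84}. A split curve has finitely many $k'/k$-forms, so there are finitely many possible $X_2$. If one of them satisfies the hypothesis for all $n$, then it is isomorphic to $X_1$, by compactness and Theorem~\ref{thm:four} (or Lemma~\ref{lem:type}(3)). The others are all excluded once $n$ is large.
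\end{proof}

\section{Optimality of the bounds}\label{sec:examples}

In this section, we prove Theorem~\ref{I:sharp}. The examples in characteristic zero are pairs of Galois conjugate curves.

\begin{lemma}\label{lem:conjugate}
Let $F\subset K$ be Galois extensions of $\Q$, and let $X\subset\mathbb A^1_F$ be a nonempty open subscheme. Suppose that the action of $G_F$ on $\Delta_X^{\nil c}$ through the section $s$ factors through $\Gal(K/F)$. If $\gamma\in G_\Q$ has central image in $\Gal(K/\Q)$, then $\gamma$ induces a $G_F$-isomorphism $\Pi_X^{\nil c}\to\Pi_{\gamma X}^{\nil c}$. The same holds for the pro-$\ell$ quotients.
\end{lemma}

\begin{proof}
The action of $\gamma$ on Puiseux series gives an isomorphism $\gamma_*$ of the geometric groups. It carries the action of $\sigma\in G_F$ to that of $\gamma\sigma\gamma^{-1}$. These two elements have the same image in $\Gal(K/F)$. So $\gamma_*$ is $G_F$-equivariant and extends to the semidirect products.
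\end{proof}

Let $\omega$ be a primitive cube root of unity.

\begin{proposition}\label{ex:two}
Over $k=\Q(\omega)$, the curves
\[
X_1=\mathbb A^1_k\setminus\{t^3=\omega\},\qquad X_2=\mathbb A^1_k\setminus\{t^3=\omega^2\}
\]
are not isomorphic, but $\Pi_{X_1}^{\nil2}\cong_{G_k}\Pi_{X_2}^{\nil2}$.
\end{proposition}

\begin{proof}
An isomorphism would fix the unique rational cusp $\infty$ and the barycentre $0$ of the other cusps. It would thus be $t\mapsto at$ with $a\in k$ and $a^3=\omega$, which is impossible.

In the coordinate $t/\sqrt{-3}$, the finite cusps of $X_1$ lie in $\Q^{\mathrm{ab}}$, and their differences are roots of unity. By \eqref{eq:action}, the group $G_{\Q^{\mathrm{ab}}}$ acts trivially on $\Delta_{X_1}^{\nil2}$. Apply Lemma~\ref{lem:conjugate} with $K=\Q^{\mathrm{ab}}$ and with $\gamma$ a complex conjugation.
\end{proof}

\begin{proposition}\label{ex:three}
Let $\ell$ be odd. There are non-isomorphic hyperbolic curves $X_1$, $X_2$ of genus zero over a quadratic field $F$ such that $\Pi_{X_1}^{\ell,\nil3}\cong_{G_F}\Pi_{X_2}^{\ell,\nil3}$. If $\ell\neq5$, they can be taken to have five cusps.
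\end{proposition}

\begin{proof}
We choose a split curve $X$ over $F$ and an automorphism $w$ of order $m$ prime to $\ell$. Let $U\rtimes\Gm\subset\tilde P$ be the Zariski closure of the action of $G_F$ on $N_3(X)$ through $s$. Write $\varepsilon$ for the quadratic character of $F$.

If $\ell\neq5$, take
\[
F=\Q(\sqrt5),\qquad X=\mathbb A^1\setminus\{0,1,\theta,\theta^2\},\qquad w(t)=\theta^2/(\theta^2-t),\qquad m=5.
\]
All differences of finite cusps lie in $\pm\theta^{\Z}$. By \eqref{eq:action}, the degree one part of $U$ has dimension at most one, so $U$ is abelian. By \eqref{eq:real}, its degree two part vanishes. Thus the action factors through $\Gal(K/F)$, where $K=F(\mu_{\ell^\infty},\theta^{1/\ell^\infty})$. The conjugate of $\theta$ is $-\theta^{-1}$. So $K/\Q$ is Galois, and $G_\Q$ acts on $\Gal(K/F(\mu_{\ell^\infty}))$ by $\psi:=\chi\varepsilon$.

If $\ell=5$, take $F=\Q(\omega)$ and $X=\mathbb A^1\setminus\{0,1,-\omega\}$. Let $w$ be a rotation of order $m=3$ of this equilateral triangle. By \eqref{eq:action}, the group $U$ is concentrated in degree two. Thus the action factors through $\Gal(K/F)$, where $K$ is the extension of $F(\mu_{\ell^\infty})$ cut out by $H^1(F,\Q_\ell(2))$. By \ref{F1} for $\Q$, the group $G_\Q$ acts on this space by $\varepsilon$. So $K/\Q$ is Galois, and $G_\Q$ acts on $\Gal(K/F(\mu_{\ell^\infty}))$ by $\psi:=\chi^2\varepsilon$.

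In both cases $F\not\subset\Q(\mu_{\ell^\infty})$, and $-1$ is a square in $\Z_5$. Hence there is $\gamma\in G_\Q$ with $\varepsilon(\gamma)=-1$ and $\psi(\gamma)=1$. Replace $\gamma$ by its prime-to-$\ell$ part. Conjugation by $\gamma$ is trivial on the abelian pro-$\ell$ group $\Gal(K/F(\mu_{\ell^\infty}))$ and on the abelian quotient $\Gal(F(\mu_{\ell^\infty})/\Q)$. The automorphisms of $\Gal(K/\Q)$ with this property form a pro-$\ell$ group, so $\gamma$ is central. Lemma~\ref{lem:conjugate} gives a $G_F$-isomorphism $\Pi_X^{\ell,\nil3}\to\Pi_{\gamma X}^{\ell,\nil3}$. Its geometric part $\gamma_*$ carries the outer action of $w$ to that of the conjugate automorphism $\gamma w$.

Choose a surjection $\eta\colon G_F\to\Z/m$. Let $X_1$ and $X_2$ be the twists of $X$ and $\gamma X$ by $w^\eta$ and $(\gamma w)^\eta$. Then $\gamma_*$ is an outer $G_F$-isomorphism $N_3(X_1)\to N_3(X_2)$. The obstruction to extending it to the arithmetic groups lies in $H^2(G_F,Z)$, where $Z$ is the centre of $N_3(X_2)$. It vanishes on $\ker\eta$, whose index is prime to $\ell$. Hence it vanishes.

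An $F$-isomorphism $X_1\to X_2$ would give an isomorphism $X\to\gamma X$ over $\bar F$. This is defined over $F$, as both curves are split, and therefore conjugates $w$ to $\gamma w$. In the first case this is impossible, because the invariant $\mathrm{tr}^2/\det$ equals $\theta^2$ for $w$ and $\theta^{-2}$ for $\gamma w$. In the second case it is impossible because $w$ and $\gamma w$ have different multipliers at their unique fixed cusps.
\end{proof}

\begin{proposition}\label{ex:finite}
Let $p>0$, $\ell\neq p$ and $c\geq1$. There are split curves of type $(0,4)$ over a finite field $k$ of characteristic $p$ which have $G_k$-isomorphic $\Pi^{\ell,\nil c}$ and are not isomorphic up to Frobenius twist.
\end{proposition}

\begin{proof}
Let $\#k=q=p^f$, where $f$ is prime to $\ell(\ell-1)$. The extension $\Pi_{X_\lambda}^{\ell,\nil c}$ is determined by the action of a lift of Frobenius. This is an automorphism of the fixed group $N$ that induces $q$ on $T$. Conjugating successively by automorphisms that are trivial modulo $N(j+1)$, we see that there are at most
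\[
\prod_{j=1}^{c-1}\#\bigl(\Hom(T,\gr^{j+1})/(q^j-1)\bigr)
\]
conjugacy classes of such automorphisms. This bound does not depend on $f$, since $q^j-1$ and $p^j-1$ have the same $\ell$-adic valuation. On the other hand, the curves $X_\lambda$ fall into at least $(q-2)/(6f)$ classes up to isomorphism and Frobenius twist. Now take $f$ large.
\end{proof}

\begin{thebibliography}{Nak90b}

\bibitem[BD94]{BD94} A.~Beilinson and P.~Deligne, \emph{Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, Proc. Sympos. Pure Math. \textbf{55}, Part~2 (1994), 97--121.

\bibitem[Bor74]{Bor74} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974), 235--272.

\bibitem[DF85]{DF85} W.~G.~Dwyer and E.~M.~Friedlander, \emph{Algebraic and \'etale $K$-theory}, Trans. Amer. Math. Soc. \textbf{292} (1985), 247--280.

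\bibitem[DG05]{DG05} P.~Deligne and A.~B.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 1--56.

\bibitem[FW84]{FW84} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Aspects of Mathematics E6, Vieweg, 1984.

\bibitem[Iha86]{Iha86} Y.~Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. \textbf{123} (1986), 43--106.

\bibitem[Iha91]{Iha91} Y.~Ihara, \emph{Braids, Galois groups, and some arithmetic functions}, Proc. ICM (Kyoto, 1990), Math. Soc. Japan, 1991, 99--120.

\bibitem[IKY87]{IKY87} Y.~Ihara, M.~Kaneko and A.~Yukinari, \emph{On some properties of the universal power series for Jacobi sums}, Adv. Stud. Pure Math. \textbf{12} (1987), 65--86.

\bibitem[Moc99]{Moc99} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. \textbf{138} (1999), 319--423.

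\bibitem[Nak90a]{Nak90a} H.~Nakamura, \emph{Rigidity of the arithmetic fundamental group of a punctured projective line}, J. Reine Angew. Math. \textbf{405} (1990), 117--130.

\bibitem[Nak90b]{Nak90b} H.~Nakamura, \emph{Galois rigidity of the \'etale fundamental groups of punctured projective lines}, J. Reine Angew. Math. \textbf{411} (1990), 205--216.

\bibitem[Sou79]{Sou79} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979), 251--295.

\bibitem[Sou81]{Sou81} C.~Soul\'e, \emph{On higher $p$-adic regulators}, Lecture Notes in Math. \textbf{854}, Springer, 1981, 372--401.

\bibitem[Tam97]{Tam97} A.~Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997), 135--194.

\bibitem[Yam24]{Yam24} N.~Yamaguchi, \emph{The metabelian Grothendieck conjecture for genus zero curves over finitely generated fields}, arXiv:2407.09906.

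\bibitem[Yam26]{Yam26} N.~Yamaguchi, \emph{Metabelian geometry of hyperbolic curves I}, arXiv:2612.06709.

\bibitem[Zag07]{Zag07} D.~Zagier, \emph{The dilogarithm function}, in: Frontiers in Number Theory, Physics, and Geometry II, Springer, 2007, 3--65.

\end{thebibliography}

\end{document}
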